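\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Hit}{\operatorname{Hit}_n(S)}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Pressure volume of the Hitchin moduli space]{Pressure volume of the moduli space of unmarked Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed surface $S$ of genus at least two and any $n$, we prove that the quotient of the $\operatorname{PSL}(n,\R)$-Hitchin component by the mapping class group has finite volume for the pressure metric. We exhaust the quotient by subsets on which projective invariants are bounded in terms of a parameter $t$, and show that the volume of the complement decays like a power of $t$. It follows that the isometry group of the pressure metric is generated by the extended mapping class group and a compact normal subgroup.
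\end{abstract}

\maketitle

\section{Introduction}

The moduli space of Riemann surfaces has finite Weil--Petersson volume, and Mirzakhani \cite{Mir07} computed this volume by integrating in Fenchel--Nielsen coordinates. Let $S$ be a closed oriented surface of genus $g\geq2$. In higher rank the Teichm\"uller space is replaced by the Hitchin component $\Hit$ \cite{Hit92}, a cell of dimension $d=(2g-2)(n^2-1)$. The mapping class group acts on it properly \cite{Lab08}, and we write $\mathcal H(S):=\Hit/\Mod(S)$.

The Weil--Petersson symplectic form extends to $\Hit$ as the Goldman form. For $n\geq3$ the Goldman volume of $\mathcal H(S)$ is infinite \cite{LM09,CJ}, and so is that of the thick part \cite{AKKLJ26}. For $n=3$, finite numbers have been obtained by Sun \cite{Sun20}, who bounds the projective invariants on surfaces with boundary, and by Cao \cite{Cao26}, who inserts a weight.

The Weil--Petersson metric also has an extension. Building on work of Thurston, Wolpert and McMullen \cite{McM08}, Bridgeman, Canary, Labourie and Sambarino \cite{BCLS15} constructed the \emph{pressure metric} $\PP$, a $\Mod(S)$-invariant analytic Riemannian metric on $\Hit$. In \cite{BCS18}, Bridgeman, Canary and Sambarino proposed to determine which global properties of the Weil--Petersson metric hold for $\PP$. The metric has been computed along the Fuchsian locus \cite{LW18}. The closest result at infinity that we know is due to Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM}, who show that certain bending paths have finite length. For the analogous metrics on spaces of graphs, see \cite{ACR23}. To our knowledge, finiteness of the volume was open for every $n\geq3$.

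Let $t(\rho)$ be the least $t\geq2$ such that the closed curves of Hilbert length at most $t$ fill $S$, and let $\mathcal H^t(S):=\{\rho\in\mathcal H(S): t(\rho)\leq t\}$.

\begin{thm}[Main Theorem \ref{thm:main}]
For all $n\geq2$ and $g\geq2$, the pressure volume of $\mathcal H(S)$ is finite. Moreover
$\Vol_\PP(\mathcal H(S)\setminus\mathcal H^t(S))\leq Ct^{-1/9}$, where $C$ depends only on $n$ and $g$.
\end{thm}

So $\mathcal H(S)$ carries a canonical probability measure, with no cut-off and no weight. It is asked in \cite{BCS18} whether the isometry group of $\PP$ is generated by the extended mapping class group and the contragredient involution. We answer this up to a compact group, which we do not determine.

\begin{thm}[Theorem \ref{thm:isom}]
The isometry group of $(\Hit,\PP)$ is the product of a compact normal subgroup and the image of the extended mapping class group.
\end{thm}

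The plan of the proof is taken from Sun \cite{Sun20}. One exhausts the moduli space by subsets with bounded projective invariants and integrates in coordinates subordinate to a pants decomposition. Each twist then runs over an interval no longer than its curve, and the coordinate volume grows only polynomially. In \cite{Sun20} the volume form is constant in the coordinates. There is no such formula for $\PP$, and we use three substitutes.
\begin{enumerate}
\item We expand lengths as sums of logarithms of cross ratios. As in identities of McShane type, the terms are controlled by the masses of disjoint sets (Lemma \ref{lem:cross}).
\item With this expansion, we bound $\PP$ by the Hessian of a convex function with controlled gradient (Proposition \ref{prop:hess}).
\item Near infinity, we find one direction in which the moduli space is thin. It is the twist along a short curve, a gluing parameter of a rarely crossed curve (Proposition \ref{prop:rare}), or the direction which scales all coordinates.
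\end{enumerate}
Our description of geodesics is a version of Zhang's description by binodal edges \cite{Zha15}. Lemma \ref{lem:words} is close to the length estimates of Zhang and Martone--Zhang \cite{Zha15,MZ19}.

Two questions are left open.
\begin{enumerate}
\item What is the best exponent in the Main Theorem?
\item Is the compact group generated by the contragredient involution?
\end{enumerate}

\section{Hitchin representations}

\subsection{Lengths, currents and the pressure metric}
Fix a hyperbolic metric on $S$ and put $\pi=\pi_1(S)$. Geodesics are oriented, and a \emph{current} is a $\pi$-invariant Radon measure on the space of geodesics of $\widetilde S$. For $\rho\in\Hit$ and $\gamma\neq1$, let $\lambda_1>\dots>\lambda_n$ be the moduli of the eigenvalues of $\rho(\gamma)$. Put
\[
\ell(\gamma):=\log\lambda_1,\qquad a_i(\gamma):=\log(\lambda_i/\lambda_{i+1}),\qquad |\gamma|:=\log(\lambda_1/\lambda_n).
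\]
We call $a_i$ the \emph{root lengths} and $|\gamma|$ the \emph{Hilbert length}. Note that $|\gamma|/n\leq\ell(\gamma)\leq|\gamma|$. The \emph{entropy} $h=h(\rho)$ is the exponential growth rate of the number of conjugacy classes with $\ell\leq T$. We use the following known results.

\begin{thm}\label{thm:known}
Let $\rho\in\Hit$.
\begin{enumerate}
\item \cite{Lab06,FG06} There is a continuous equivariant map $\xi=(\xi^1,\dots,\xi^{n-1})$ from $\partial\widetilde S$ to the flag variety, sending distinct triples to generic triples.
\item \cite{BCLS18,MZ19} There is a current $\nu$ such that, for disjoint arcs,
\[
\nu([p,p']\times[q,q'])=\left|\log\frac{\langle p,q\rangle\langle p',q'\rangle}{\langle p,q'\rangle\langle p',q\rangle}\right|.
\]
Here $\langle p,q\rangle$ pairs a covector defining $\xi^{n-1}(p)$ with a vector spanning $\xi^1(q)$. The geodesics crossing a fundamental segment of the axis of $\gamma$ in a given direction have mass $|\gamma|$.
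\item \cite{BCLS15,PP90} Each $\ell_\sigma$, $\sigma\in\Hit$, extends linearly and continuously to currents, analytically in $\sigma$. The function $h$ is analytic. As $s\downarrow h(\rho)$, the sum $\sum_\delta e^{-s\ell_\rho(\delta)}\delta$ over primitive closed geodesics diverges, and converges projectively to the Bowen--Margulis current $\mu$. This current is ergodic, has full support, and gives no mass to the geodesics with a given endpoint.
\item \cite{BCLS15} Normalize $\mu$ by $h(\rho)\ell_\rho(\mu)=1$. Then $\sigma\mapsto h(\sigma)\ell_\sigma(\mu)$ is minimal at $\rho$. Its Hessian there is, by definition, $\PP$.
\item \cite{PS17} We have $h(\rho)\leq2$.
\end{enumerate}
\end{thm}

By (4), the function $\ell_\sigma(\mu)-1/h(\sigma)$ vanishes to second order at $\rho$. So in any coordinates
\begin{equation}\label{eq:P}
d(1/h)=d\ell(\mu),\qquad \PP/h=\Hess\ell(\mu)-\Hess(1/h).
\end{equation}
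Here and below, \emph{the current is held fixed when we differentiate}.

Suppose that $\delta$ is homotopic to a path in a union of closed geodesics $\gamma_1\cup\dots\cup\gamma_j$, and that the path runs at most $N$ times over each edge of this graph. Every geodesic crossing the axis of $\delta$ crosses the lifted path. Hence
\begin{equation}\label{eq:graph}
|\delta|\leq4N(|\gamma_1|+\dots+|\gamma_j|).
\end{equation}

\subsection{Turns and words}
Let $\mathcal P$ be a pants decomposition. Cut each pair of pants into two ideal triangles, each spiralling to all three boundary curves, and lift the resulting lamination to $\widetilde S$. When a geodesic crosses a triangle, its \emph{pivot} is the common vertex of the two sides crossed.

\begin{defn}
A \emph{turn} $e$ is a co-oriented isolated leaf with endpoints labelled $p(e),q(e)$. A geodesic \emph{makes} this turn if it crosses the leaf in the given direction, with pivot $p(e)$ just before and $q(e)$ just after. The \emph{type} of $e$ is its $\pi$-orbit.

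A \emph{word} $w$ is the $\pi$-orbit of a sequence $(e_0,\dots,e_L)$ of consecutive turns of a geodesic. We put $L(w)=L$. The word is a \emph{syllable} if $L=1$. It is \emph{closed} if $L\geq1$ and $e_0,e_L$ have the same type.
\end{defn}

There are finitely many types. Up to its boundary, the set of geodesics making the turn $e$ is a product $B(e)=I^-(e)\times I^+(e)$ of two disjoint closed arcs. Similarly, the geodesics following $w$ form the box $B(w)=I^-(e_0)\times I^+(e_L)$. Words with matching end types can be concatenated. Any two types are joined by a word, because the geodesic flow is transitive.

Consider a geodesic sharing no endpoint with a leaf. It makes a bi-infinite sequence of turns. Between consecutive turns, it crosses either finitely many triangles with a common pivot, or one lift of a pants curve together with an infinite fan of triangles on each side. In the second case we say that the syllable \emph{crosses} that curve. Up to cyclic permutation, closed words correspond to the conjugacy classes which are not powers of pants curves.

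Attach to a co-oriented leaf the $n$ lines $\xi^i(\text{left end})\cap\xi^{n+1-i}(\text{right end})$. If the leaf is isolated, choose a unimodular basis in these lines so that $\xi^1$ of the third vertex of the next triangle is spanned by $(1,\dots,1)$. If a geodesic crosses $e$ and later $e'$, let $M(e,e')$ express the basis at $e'$ in the basis at $e$. We shall see that its entries are non-negative, after a choice of overall sign. Put $M(w)=M(e_0,e_L)$. For a closed word, this matrix is conjugate to the holonomy up to sign.

\subsection{Projective invariants}
Bonahon and Dreyer \cite{BD14} parametrize $\Hit$ by the triangle invariants and the shear invariants of all leaves. After a rational linear change \cite{Zha15}, the parameters are:
\begin{itemize}
\item the root lengths $a_i(\gamma)>0$ of the pants curves;
\item $(n-1)(n-2)$ real internal parameters for each pair of pants;
\item $n-1$ real gluing parameters for each pants curve.
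\end{itemize}
Call \emph{monomial} the exponential of a rational linear form in the root lengths and internal parameters. By \cite[Section 9]{FG06}, if $e,e'$ are two sides of a triangle, then $M(e,e')$ is upper triangular when the pivot is on the left, and lower triangular otherwise. Its diagonal entries are monomials. Its other entries on that side of the diagonal are non-empty sums of monomials. We call it a \emph{triangle matrix}.

We replace each root length $a_i$ by the \emph{length coordinate} $z_i\in\R$ defined by
\[
a_i=\log(1+e^{z_i}).
\]
The gluing parameters are adjusted in the next proof. The resulting diffeomorphism $z:\Hit\to\R^d$ is called a \emph{chart}.

\begin{notation}
We use finitely many charts. The letters $C,c$ denote positive constants which depend only on $S$, $n$ and these charts, and may change from line to line. A subscript such as $C_\varepsilon$ indicates a further dependence. Numbered constants $c_0,C_0,C_1,\dots$ stay fixed.
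\end{notation}

\begin{lem}\label{lem:entries}
The syllables fall into finitely many families $(b_k)_{k\geq0}$, some of which consist of $b_0$ alone. Each family has fixed end types and is attached to a pants curve $\gamma$. We call $k$ the \emph{winding}. The following hold.
\begin{enumerate}
\item Each entry of $M(b_k)$ equals $e^{-\psi}\sum e^{\phi}$, with at most $C$ terms of the form
\[
\phi=\phi_0+k\log\lambda+\chi .
\]
Here $\phi_0$ belongs to a fixed finite list of rational linear forms in $(z,a)$, and $\lambda$ is the modulus of an eigenvalue of $\rho(\gamma^{\pm1})$. The function $\psi$ depends only on the family. It is the logarithm of a polynomial in the $e^{z_i}$ with positive coefficients, so it is convex.
\item The function $\chi$ depends only on the length coordinates. For $0\leq j\leq3$,
\[
(1+|z_{i_1}|)\cdots(1+|z_{i_j}|)\,|\partial_{i_1}\cdots\partial_{i_j}\chi|\leq C\log^3(2+k).
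\]
\item If $2n\leq k\leq k'\leq2k$, then $M(b_{k'})\leq Ce^{(k'-k)|\gamma|}M(b_k)$ entrywise.
\item The gluing coordinates of $\gamma$ occur only in syllables crossing $\gamma$. Up to sign and order, the Dehn twist along $\gamma$ adds to them the root lengths of $\gamma$. It fixes the other coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
A fan is periodic under a pants curve, with period two triangles. So with finitely many exceptions, a non-crossing syllable has matrix $XA^kX'$. Here $X,X'$ are fixed non-empty products of triangle matrices, and the triangular matrix $A$ represents $\rho(\gamma^{\pm1})$.

An entry of $A^k$ is a sum over strictly monotone chains of indices $i_0,\dots,i_r$ with $r\leq k$. A chain contributes $A_{i_0i_1}\cdots A_{i_{r-1}i_r}\lambda^{k-r}e^\chi$, where $\lambda$ is the largest diagonal entry along the chain and
\[
e^\chi=\sum_{k_1+\dots+k_r\leq k-r}e^{-k_1\beta_1-\dots-k_r\beta_r}.
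\]
Each $\beta_s$ is a sum of consecutive root lengths of $\gamma$. This proves (1) for these syllables, with $\psi=0$. The map $k_s\mapsto\lfloor k_s/4\rfloor$ is at most $4^r$-to-one and does not decrease the summand, which gives (3).

For (2), regard the summands as probability weights. Given the other variables, $k_s$ has a truncated geometric law. If $a_i$ occurs in $\beta_s$ and $p\leq3$, it follows that
\[
\mathbb E(k_s^p)\leq C\min\{k^p,\ e^{-a_i}(1+a_i^{-p})\}.
\]
For $1\leq j\leq3$ we have $|a_i^{(j)}(z_i)|\leq C\min\{1,e^{z_i}\}$. So the $L^3$-norm of $k_sa_i^{(j)}$ is at most $Ce^{-z_i/3}$ if $z_i\geq0$, and at most $C\min\{1,ke^{z_i}\}$ if $z_i<0$. Multiplied by $(1+|z_i|)^j$, it is at most $C\log^j(2+k)$. The derivatives of $\chi$ are sums of cumulants of these variables, so H\"older's inequality gives (2).

Now consider a crossing of $\gamma$. Let $A,A'$ be the period matrices of the fans before and after it, with diagonal parts $A_0,A_0'$. The leaves of both fans converge to the axis. Hence the unitriangular matrices
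\[
U=\lim A^kA_0^{-k},\qquad V=\lim (A_0')^{-k}(A')^k
\]
pass from the first fan to an eigenbasis of $\rho(\gamma)$, and from an eigenbasis to the second fan. By the chain formula, their entries are sums of monomials times products of factors $(e^\beta-1)^{-1}$. Each $e^\beta-1$ is a polynomial in the $e^{z_i}$ with positive coefficients. Let $e^\psi$ be a product of these which clears all denominators.

The two eigenbases differ by a diagonal matrix $G$. It can be taken positive, because $\xi^1$ of a point beyond the second fan has positive coordinates in both. We take the logarithms of the ratios of consecutive entries of $G$ as \emph{gluing coordinates}. They differ from those of \cite{BD14} by analytic functions of the other coordinates. Reversing the direction of crossing inverts $G$, reverses its order and multiplies its entries by monomials.

The crossing syllables thus have matrices $XUGA_0^{\pm k}VX'$, with $X,X'$ as before. This gives (1)--(3) with $\chi=0$. A Dehn twist replaces $G$ by $GA_0^{\pm1}$, which gives (4).
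\end{proof}

For a turn $e$, let $\iota(e)\in\{1,n\}$ be the index of the basis vector spanning $\xi^1(q(e))$. The dual covector with that index defines $\xi^{n-1}(p(e))$. Row $\iota(e)$ of the triangle matrix after $e$ is positive, and so is column $\iota(e)$ of the one before $e$.

\begin{defn}
Let $f(w)$ be the logarithm of the $(\iota(e_0),\iota(e_L))$ entry of $M(w)$, and let $\Delta(e):=\nu(B(e))$. For a syllable put $E(w):=f(w)$. If $w=bw^\circ b'$ with syllables $b,b'$, put
\[
E(w):=f(bw^\circ b')-f(bw^\circ)-f(w^\circ b')+f(w^\circ).
\]
\end{defn}

Empty words have $f=0$. By telescoping, $f(w)$ is the sum of $E$ over all occurrences of non-empty subwords of $w$.

\begin{lem}\label{lem:cross}
\begin{enumerate}
\item If $w,w'$ meet at $e$, then $0\leq f(ww')-f(w)-f(w')\leq\Delta(e)$.
\item If $w$ is closed and based at $e$, then $f(w)\leq\ell(w)\leq f(w)+\Delta(e)$.
\item If $L(w)\geq2$, then $|E(w)|\leq\nu(B(w^\circ))$. For every $L$, the sum of $\nu(B(u))$ over the words $u$ with $L(u)=L$ is at most the sum of $\Delta(e)$ over all types.
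\end{enumerate}
\end{lem}

\begin{proof}
We have $e^{f(w)}=|\langle p(e_0),q(e_L)\rangle|$ for the chosen bases. So the difference in (1) is the logarithm of a cross ratio of two points of $I^-(e)$ and two points of $I^+(e)$. It is non-negative because the matrices are. Theorem \ref{thm:known}(2) gives the upper bound. The same argument bounds $E(w)$.

A closed word has a positive matrix, since it begins and ends with triangle matrices of opposite kinds. So $\ell(w)=\lim f(w^j)/j$, and (2) follows from (1).

Finally, for fixed $L$ and a fixed initial turn $e$, the boxes $B(u)$ lie in $B(e)$ and have disjoint interiors. Their boundaries are $\nu$-null, since $\xi$ is continuous.
\end{proof}

\begin{lem}\label{lem:proper}
Each closed curve satisfies $|\delta|\leq C_\delta(1+|z|)$. There is a finite set $F$ of closed curves with $|z|\leq C(1+\max_F|\delta|)$. For each pair of pants $P$, there is a finite set $F_P$ of curves in $P$ such that $\Delta(e)\leq C\max_{F_P}|\delta|$ for the turns $e$ in $P$.
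\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:entries}. The Hitchin component is closed in the character variety, on which finitely many traces give a proper map. So $\max_Fe^{|\delta|}$ is proper for some finite $F$. It is a semialgebraic function of the $e^{z_i}$. Hence the maximum of $e^{|z|}$ on its sublevel set of height $R$ is semialgebraic in $R$, and grows at most polynomially. Here $|z|$ is the sup norm.

Every geodesic in the compact set $B(e)$ meets the interior of the lift of $P$. So it crosses the axis of an element of $\pi_1(P)$ transversally. This is an open condition, and compactness gives the last claim.
\end{proof}

\section{Bounded moduli spaces}

\subsection{Choice of coordinates}
Suppose that two closed geodesics of Hilbert length at most $T$ cross, or that one crosses itself. The two loops at the crossing point generate a quasiconvex free group of rank two. By \eqref{eq:graph}, its elements of word length $j$ have length at most $CjT$. Counting them gives
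\begin{equation}\label{eq:collar}
hT\geq c_0
\end{equation}
for a constant $c_0>0$. In particular $h\,t(\rho)\geq c_0$. Also, the primitive geodesics with $h|\gamma|<c_0$ form a simple multicurve $\sigma_0$.

Consider the union of the closed geodesics of Hilbert length at most $T$. Each of its components either is a simple curve, which we call \emph{isolated}, or fills the interior of a subsurface with geodesic boundary. Let $Y(T)$ be the union of these open subsurfaces. Let $\sigma(T)$ consist of $\partial Y(T)$ and the isolated curves. By topological complexity, the pair $(Y(T),\sigma(T))$ changes at most $N_0=N_0(S)$ times as $T$ grows. For the same reason, a bounded number of the geodesics suffice to fill $Y(T)$.

\begin{prop}\label{prop:chart}
There are finitely many charts and a constant $C_0$ with the following property. Let $2\leq t\leq t(\rho)\leq2t$ and $c_0/h\leq T\leq2t$. After applying a mapping class to $\rho$, one of the charts satisfies:
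\begin{enumerate}
\item[(a)] $|z|\leq C_0t$ and $\sigma_0\subset\mathcal P$;
\item[(b)] $\sigma(T)\subset\mathcal P$, and $|\delta|\leq C_\delta T$ for every curve $\delta$ homotopic into $Y(T)$.
\end{enumerate}
In place of {\rm(b)} we may require:
\begin{enumerate}
\item[(c)] each $\gamma\in\mathcal P$ has a gluing coordinate of absolute value at most $|\gamma|$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the union of $\sigma_0$, the isolated curves, and boundedly many geodesics of length at most $T$ filling $Y(T)$. Repeatedly delete an edge not in $\sigma_0$ which separates a complementary disc from another complementary region, and prune vertices of valence one. The resulting graph $\Gamma_1$ carries the same curves. Each component of $S\setminus\sigma_0$ contains at most one of its complementary discs, so $\chi(\Gamma_1)$ is bounded.

Add boundedly many geodesics of length at most $2t$ filling $S$, and repeat the deletion while keeping $\Gamma_1$. We get a filling graph $\Gamma_2$ with bounded Euler characteristic.

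There are finitely many tuples $(S,\Gamma_2,\Gamma_1,\sigma_0)$ up to orientation-preserving homeomorphism, and $\Gamma_1$ determines $Y(T)$ and $\sigma(T)$. For each class fix a representative and a chart with $\sigma_0\cup\sigma(T)\subset\mathcal P$. By \eqref{eq:graph} we get (b), and $|\delta|\leq C_\delta t$ for every $\delta$. Lemma \ref{lem:proper} gives (a).

For (c), use Dehn twists along $\gamma$ to reduce the gluing coordinate which is shifted by the largest root length. The other gluing coordinates move by at most $Ct$, so (a) persists.
\end{proof}

It follows that each $\mathcal H^t(S)$ is relatively compact in $\mathcal H(S)$.

\begin{defn}
A representation with $t\leq t(\rho)\leq2t$ is in \emph{normal position} if {\rm(a)} holds. A point of a chart is \emph{$t$-reduced} if
\[
|z|\leq2C_0t,\qquad ht\geq c_0/4,\qquad h|w|\geq c_0/4\ \text{ for all closed words }w.
\]
At such a point we put $\theta:=2+ht$. The \emph{size} of a syllable is $\|b_k\|:=1+k|\gamma|/t$. The size $\|w\|$ of a word is the sum of the sizes of its syllables.
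\end{defn}

A representation in normal position is $t$-reduced.

\subsection{Lengths and frequencies of words}
In this subsection we work at a $t$-reduced point. We have $\Delta(e)\leq Ct$ and $|\gamma|\geq e^{-Ct}$ for $\gamma\in\mathcal P$. The non-zero entries of the fixed matrices in Lemma \ref{lem:entries} lie between $e^{-Ct}$ and $e^{Ct}$. The row of $X$ and the column of $X'$ which enter $f(b_k)$ are positive, so $f(b_k)\geq k|\gamma|/n-Ct$. With Lemma \ref{lem:cross} this gives
\begin{equation}\label{eq:size}
t\|w\|/n-CtL(w)\leq f(w)\leq Ct\|w\|,\qquad f(w)\geq-Ct.
\end{equation}
For the last inequality, close up $w$ by a word from a fixed finite list and use $\ell\geq0$.

\begin{lem}\label{lem:words}
Let $r\geq c$. If every closed subword of $w$ has $\ell\geq3r$, then
\[
L(w)\leq C(1+t/r)^n\bigl(1+(f(w)+Ct)/r\bigr).
\]
Consequently, every word satisfies
\begin{equation}\label{eq:lower}
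hf(w)\geq\theta^{-C}\|w\|-C\theta.
\end{equation}
\end{lem}

\begin{proof}
Let $f_j$ be the value of $f$ on $(e_j,\dots,e_L)$. Let $v_j$ be column $\iota(e_L)$ of $M(e_j,e_L)$, divided by $e^{f_j}$. Then
\[
M(e_i,e_j)v_j=e^{f_i-f_j}v_i\qquad(i<j).
\]
Coordinate $\iota(e_j)$ of $v_j$ equals $1$. Because of the positive row of the triangle matrix after $e_j$, all coordinates of $v_j$ are at most $e^{Ct}$. Because of the positive column of the one before, each column of $M(e_i,e_j)$ is at most $e^{Ct}$ times column $\iota(e_j)$. So for a large constant $C'$, the vectors $\tilde v_j=v_j+e^{-C't}(1,\dots,1)$ satisfy
\[
M(e_i,e_j)\tilde v_j\leq e^{r+f_i-f_j}\tilde v_i .
\]

Colour $j$ by the type of $e_j$ and the integer parts of the coordinates of $r^{-1}\log\tilde v_j$. There are at most $C(1+t/r)^n$ colours. If $i<j$ have the same colour, then $M(e_i,e_j)\tilde v_j\leq e^{2r+f_i-f_j}\tilde v_j$. This bounds the spectral radius of a closed subword, so $f_i-f_j\geq r$.

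Sum over the consecutive occurrences of the most frequent colour. By \eqref{eq:size} and superadditivity, the two end pieces contribute at least $-Ct$. This proves the first claim. Taking $r=c_0/(12nh)$ and using \eqref{eq:size} gives \eqref{eq:lower}.
\end{proof}

Put $m[w]:=\mu(B(w))/\sum_e\mu(B(e))$, the sum being over all types. This defines an ergodic shift-invariant probability measure $m$ on sequences of syllables. We also write $m$ for the corresponding multiple of $\mu$.

Closing a typical geodesic at its returns to the initial type produces closed geodesics which equidistribute to $\mu$. So for the initial words $w$ of a typical sequence, $f_\sigma(w)/L(w)\to\ell_\sigma(m)$ for every $\sigma$. By \eqref{eq:lower},
\begin{equation}\label{eq:mass}
\mu=m/(h\ell(m)),\qquad h\ell(m)\geq\theta^{-C}.
\end{equation}

\begin{lem}\label{lem:gibbs}
\begin{enumerate}
\item If $w,w'$ both go from type $e$ to type $e'$, then
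\[
m[w]e^{hf(w)}\leq e^{h\Delta(e)+h\Delta(e')}\,m[w']e^{hf(w')}.
\]
\item For every word, $m[w]\leq\exp(C\theta-\theta^{-C}\|w\|)$.
\item For every pants curve, $|\gamma|\geq te^{-C\theta}$. Hence $k\leq e^{C\theta}\|b_k\|$.
\item For $k\geq1$ we have $m[ub_ku']\leq C\theta\|b_k\|k^{-1}\sum_{k'}m[ub_{k'}u']$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{thm:known}(3),
\begin{equation}\label{eq:limit}
m[w]=\lim_{s\downarrow h}Z(s)^{-1}\sum_ue^{-s\ell(wu)},
\end{equation}
where $u$ runs over the words closing $w$, and $Z(s)\to\infty$ does not depend on $w$. Non-primitive classes do not matter, since their contribution stays bounded. Now (1) follows from
\[
0\leq\ell(wu)-f(w)-f(u)\leq\Delta(e)+\Delta(e').
\]
For (2), compare $w$ with a word from a fixed finite list and use \eqref{eq:lower}.

Some type $e$ has $m[e]\geq c$. Extend a syllable $b$ by fixed words to a closed word based at $e$, and compare it with the empty word. By shift invariance, $m[b]\geq e^{-C\theta\|b\|}$. So there are at most $e^{C\theta}$ syllables of size at most $2$. This gives (3).

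For (4) we may assume $k\geq2n$. If $k\leq k'\leq k+k/(\theta\|b_k\|)$, then $(k'-k)h|\gamma|\leq1$. By Lemma \ref{lem:entries}(3), replacing $b_k$ by $b_{k'}$ in a closed word increases $h\ell$ by at most $C$. So $m[ub_{k'}u']\geq c\,m[ub_ku']$ by \eqref{eq:limit}. Sum over these $k'$.
\end{proof}

\subsection{Rarely crossed curves}
For $\gamma\in\mathcal P$, let $p_\gamma$ be the $m$-probability that a given syllable crosses $\gamma$.

\begin{prop}\label{prop:rare}
Let $t$ be large and $t\leq t(\rho)\leq2t$. Suppose that $\theta\geq(\log t)^4$, and that $h|\delta|\geq e^{-\sqrt\theta}$ for all closed curves $\delta$. Then $\rho$ has a translate in normal position with a pants curve $\gamma$ such that
\[
p_\gamma\leq e^{-c\theta}
\]
at every $t$-reduced point whose lengths are all within a factor $2$ of those of this translate.
\end{prop}

\begin{proof}
Let $K$ be a large constant, chosen at the end. Among the numbers $t/K^j$ with $2\leq j\leq N_0+2$, there is a $T$ with $(Y(T),\sigma(T))=(Y(KT),\sigma(KT))$. Write $Y=Y(T)$. Since $KT<t$, we have $Y\neq S$.

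Take a chart with properties (a) and (b), and work at a point as in the statement. Put $\theta_1=hT$, so that $\theta_1\geq c_K\theta$. Call a turn or a word \emph{inner} if it lies in $Y$. By Lemma \ref{lem:proper} and the choice of $T$:
\begin{itemize}
\item inner turns have $\Delta(e)\leq CT$;
\item closed words which are not inner have $\ell\geq KT/(2n)$.
\end{itemize}
Constants without a subscript do not depend on $K$.

\textbf{Words without inner syllables.}
Let $w$ be such a word, with $f(w)\leq xt$ and $x\geq1$. Lemma \ref{lem:words} with $r=KT/(6n)$, together with \eqref{eq:size}, gives $\|w\|\leq C_Kx$. By the hypothesis on short curves, at most $e^{C\sqrt\theta}$ syllables have size in a given unit interval. So there are at most $\exp(C_Kx\sqrt\theta)$ such words $w$.

If $Y$ were empty, this count would apply to all closed words and give $ht\leq C_K\sqrt\theta$. This is false for large $t$. So $\partial Y\neq\emptyset$.

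An \emph{excursion} is a non-empty word without inner syllables whose only inner turns are its two ends. For each pair of types joined by an excursion, let $x^*$ be an excursion between them which minimizes $f$. Then $f(x^*)\leq Ct$. For large $t$ the count above gives
\begin{equation}\label{eq:out}
\sum_xe^{-hf(x)}\leq e^{\theta_1-hf(x^*)},
\end{equation}
where $x$ runs over the excursions between those types.

\textbf{Inner words.}
For types $e,e'$ in the same component of $Y$, fix an inner word $w_{ee'}$ joining them. It exists because the geodesic flow of that component is transitive on its non-wandering set. By (b), $f(w_{ee'})+f(w_{e'e})\leq CT$.

Let $w$ run over the inner words from $e$ to $e'$ with a given number of syllables. Then $\sum_wm[ww_{e'e}]\leq m[e]$. Comparing $ww_{e'e}$ with the empty word by Lemma \ref{lem:gibbs}(1), we get
\begin{equation}\label{eq:in}
\sum_we^{-hf(w)}\leq e^{C\theta_1-hf(w_{ee'})}.
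\end{equation}

\textbf{Frequency of excursions.}
Let $p>0$ be the probability that an excursion starts at a given position, and condition on this event. Let $N$ be the number of types. By Kac's lemma and Markov's inequality, with probability at least $1/2$ the next $N$ excursions start within $2N/p$ syllables. Two of these $N+1$ starting turns have the same type.

The conditional measure is invariant under the first return map. So with conditional probability at least $1/(2N)$, the sequence begins with a closed word
\[
u=x_1w_1\cdots x_jw_j,\qquad j\leq N.
\]
Here the $x_i$ are excursions, and the $w_i$ are inner words, possibly empty, with at most $2N/p$ syllables.

By Lemma \ref{lem:gibbs}(1), $m[u]\leq e^{C\theta_1-hf(u)}$. Fix the types at the junctions. Let $u^*$ be the closed word obtained from $u$ by substituting the words $x^*$ and $w_{ee'}$. Superadditivity, \eqref{eq:out} and \eqref{eq:in} give
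\[
\sum_um[u]\leq(C/p)^Ne^{C\theta_1-h\ell(u^*)}\leq(C/p)^Ne^{(C-K/(2n))\theta_1}.
\]
We used that all junctions are inner, and that $u^*$ is not. Summing over the junction types, we get $p^{N+1}\leq Ce^{(C-K/(2n))\theta_1}$. For a large constant $K$ this yields $p\leq e^{-\theta_1}$.

Take $\gamma\subset\partial Y$. A syllable crossing $\gamma$ is the first or the last syllable of an excursion. Hence $p_\gamma\leq2p$.
\end{proof}

\section{Pressure volume form}

\subsection{Metrics bounded by a Hessian}
The next lemma is the usual argument for bounding affine surface area.

\begin{lem}\label{lem:convex}
Let $\PP$ be a metric on $Q=[-1,1]^d$. Suppose that $\PP\leq\Hess\Psi$, where $\Psi$ is smooth and $|\nabla\Psi|\leq R$.
\begin{enumerate}
\item For measurable $X\subset Q$, we have $\Vol_\PP(X)^2\leq CR^d\operatorname{Leb}(X)$.
\item If a vector field $v$ has $|v_i|\geq1$ on $Q$ for some $i$, then
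\[
\Vol_\PP(Q)^2\leq CR^{d-1}\int_Q\PP(v,v)\,dx.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The gradient map of $\Psi$ is injective, so $\int_Q\det\PP\leq\int_Q\det\Hess\Psi\leq CR^d$. Cauchy--Schwarz gives (1).

Let $\PP'$ be the restriction of $\PP$ to the slices $x_i=\mathrm{const}$. Then $\det\PP\leq\PP(v,v)\det\PP'$. The same argument on each slice gives $\int_Q\det\PP'\leq CR^{d-1}$. Cauchy--Schwarz gives (2).
\end{proof}

\subsection{Cubes}
From now on $t$ is large. Let $z^0$ be in normal position, with entropy $h_0$, and let $D$ satisfy
\[
\max\{\theta(z^0),(\log t)^4\}\leq D\leq t^2.
\]
Put $\kappa=D^{-C_1}$. Define coordinates $x$ by $z_i=z_i^0+s_ix_i$, where $s_i=\kappa(1+|z^0_i|)$ for length coordinates and $s_i=\kappa t$ for the others. The \emph{cube} at $z^0$ is $Q=\{|x|\leq1\}$.

For fixed $D$, any set of such points $z^0$ is covered by at most $(C\kappa^{-1}\log t)^d\leq D^C$ of their cubes. Below, gradients and Hessians are taken in $x$, and sizes are measured at $z^0$.

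Multiplying out the matrices of Lemma \ref{lem:entries}, we write
\begin{equation}\label{eq:F}
f(w)=F(w)-\psi(w),\qquad F(w)=\log\sum e^\phi.
\end{equation}
The sum has at most $C^{L(w)}$ terms. Each $\phi$ is a sum over the syllables of $w$, and so is $\psi(w)$.

\begin{lem}\label{lem:cube}
If $C_1$ is large enough, the following hold on $2Q$.
\begin{enumerate}
\item The derivatives of orders $1,2,3$ of each $\phi$ in \eqref{eq:F} are at most $D^Ct\|w\|$. Those of $f(w)$ and $E(w)$ are at most $(t\|w\|)^C$.
\item All lengths are within a factor $2$ of their values at $z^0$, every point is $t$-reduced, and $|\nabla(1/h)|\leq C/h_0$.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that for a length coordinate of $\gamma$ and $1\leq j\leq3$,
\[
(1+|z_i|)^j|a_i^{(j)}(z_i)|\leq D^C|\gamma|_{z^0}\quad\text{on }2Q,
\]
with $C$ independent of $C_1$. Fix a large constant $C'$. If $z_i^0\geq-C'D$, then $a_i$ changes by a bounded factor on $2Q$, and the claim follows from $a_i=\log(1+e^{z_i})$. Otherwise the left side is at most $Ce^{z_i^0/2}$, and we use Lemma \ref{lem:gibbs}(3).

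That lemma also gives $\log^3(2+k)\leq D^C\|b_k\|$. So by Lemma \ref{lem:entries}, the derivatives of $\phi$ are at most $\kappa D^Ct\|w\|$. This proves (1), and shows that $|\nabla f(w)|\leq\kappa D^Ct\|w\|$.

For a closed word, \eqref{eq:lower} applied to its powers gives $t\|w\|\leq D^C\ell_{z^0}(w)$. So $\ell(w)$ is Lipschitz with constant $\kappa D^C\ell_{z^0}(w)$. By the claim, the same holds for pants curves. Now (2) follows by taking $C_1$ large.
\end{proof}

\subsection{Second derivatives of the length}
Let $m$ be the measure associated with an arbitrary point of $Q$.

\begin{lem}\label{lem:tail}
\begin{enumerate}
\item Let $\eta\leq1$. Let $\mathcal W$ be a set of words with $L(w)\geq2$, $\|w\|\leq y$ and $m[w^\circ]\leq\eta$. Then on $Q$,
\[
\sum_{w\in\mathcal W}m[w]\,|\Hess E(w)|\leq(ty)^C\eta^{1/3}.
\]
\item There is a constant $C_2$ such that on $Q$,
\[
\Hess\ell(m)=\sum_{\|w\|\leq D^{C_2}}m[w]\Hess E(w)+O(e^{-2D}).
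\]
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:cross}(3), at every point of $2Q$,
\[
\sum_{\mathcal W}m[w]\,|E(w)|\leq\sum_{w^\circ}m[w^\circ]\,\nu(B(w^\circ))\leq C\eta yt.
\]
Also $\sum_{\mathcal W}m[w]\leq y$. Approximate second derivatives by second differences with step $s\leq1$. By Lemma \ref{lem:cube}(1), the sum in (1) is at most $C\eta yt/s^2+s(ty)^C$. Take $s=\eta^{1/3}$.

For (2), consider the words with $y\leq\|w\|\leq2y$, where $y\geq D^{C_2}$. Put $\eta=\exp(CD-y/D^C)$.

If $\|w^\circ\|\geq y/3$, then $m[w^\circ]\leq\eta$ by Lemma \ref{lem:gibbs}(2), and (1) applies. Otherwise an end syllable has size between $y/3$ and $2y$. By Lemma \ref{lem:gibbs}, there are at most $e^{CD}y$ such syllables, each of measure at most $\eta$. So the corresponding words have total measure at most $e^{CD}y^2\eta$, and we use Lemma \ref{lem:cube}(1).

Since $t\leq e^D$, these words contribute at most $e^{CD}y^C\exp(-y/D^C)$ to $\sum m[w]|\Hess E(w)|$. The same bound holds for $\sum m[w]|E(w)|$. For large $C_2$, the sum over $y=2^jD^{C_2}$ is at most $e^{-2D}$.

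Finally, take the expectation of $f(w)/L(w)$ over initial words and expand $f$ in subwords. Absolute convergence and the ergodic theorem give $\ell(m)=\sum_wm[w]E(w)$. The bounds above are uniform, so we may differentiate twice term by term.
\end{proof}

\begin{prop}\label{prop:hess}
At each point of $Q$, let $\mu$ be the current of that point.
\begin{enumerate}
\item We have $\Hess\ell(\mu)\leq t^C\,\Id$.
\item If $x_i$ is a gluing coordinate of $\gamma$, then $|\partial_i\ell(\mu)|+|\partial_i^2\ell(\mu)|\leq t^Cp_\gamma+e^{-D}$.
\item Let $D=(\log t)^4$ and $\varepsilon>0$. There is a smooth convex function $\Phi$ on $Q$ with $|\nabla\Phi|\leq C_\varepsilon t^{1+\varepsilon}$ and $\Hess\ell(\mu)\leq\Hess\Phi$ at every point.
\item Let $D=(\log t)^4$, and suppose that all pants curves have $|\gamma|\geq t^{3/4}$ at $z^0$. Let $v=\sum z_i\,\partial/\partial z_i$. Then
\[
|v\ell(\mu)-\ell(\mu)|\leq D^Ct^{1/4},\qquad\Hess\ell(\mu)(v,v)\leq D^Ct^{1/2}.
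\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:mass}, passing from $m$ to $\mu$ costs a factor at most $D^C$. Part (1) follows from Lemmas \ref{lem:cube}(1) and \ref{lem:tail}(2).

For (2), note that $|\partial_if(w)|$ is at most $Ct$ times the number of crossings of $\gamma$ in $w$. This bounds the first derivative. Only words crossing $\gamma$ contribute to the second derivative. Those of size at most $D^{C_2}$ have total measure at most $D^{2C_2}p_\gamma$.

For the remaining parts, give the terms of \eqref{eq:F} probabilities $P_\phi$ proportional to $e^\phi$. Then
\[
\Hess F(w)=\sum P_\phi\Hess\phi+V(w),\qquad V(w):=\tfrac12\sum P_\phi P_{\phi'}(d\phi-d\phi')^2\geq0.
\]
The functions $\psi$ cancel in $E(w)$ when $L(w)\geq2$. When $L(w)=1$ they contribute a concave term. So for $\|w\|\leq D^{C_2}$,
\begin{equation}\label{eq:HE}
\Hess E(w)\leq V(w)+V(w^\circ)+D^Ct\,\Id,
\end{equation}
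where $V(w^\circ)$ is omitted if $L(w)=1$.

\textbf{Proof of (3).}
The measure $m$ varies over $Q$, so we need a bound which does not involve it. Fix a small $\varepsilon'>0$, and call a syllable \emph{long} if its winding exceeds $t^{\varepsilon'}$.

Prescribe the number of syllables of a word. Prescribe also, at given positions, $j$ syllables of size at most $D^{C_2}$ with windings $k_1,\dots,k_j\geq1$. By repeated use of Lemma \ref{lem:gibbs}(4), these words have total measure at most
\begin{equation}\label{eq:list}
\prod_{i=1}^jD^C/k_i .
\end{equation}
So if $\|w\|\leq D^{C_2}$ and $w$ has more than $J$ long syllables, then $m[w^\circ]\leq(D^Ct^{-\varepsilon'})^{J-1}$. By Lemma \ref{lem:tail}(1), we can fix $J=J(\varepsilon')$ so that these words contribute at most $1$ to the Hessian for large $t$. Bounded values of $t$ are covered by (1).

Let $\mathcal W_0$ be the set of words of size at most $D^{C_2}$ with at most $J$ long syllables. It does not depend on the point of $Q$. By \eqref{eq:HE} and shift invariance,
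\begin{equation}\label{eq:main}
\Hess\ell(m)\leq2\sum_{w\in\mathcal W_0}m[w]V(w)+D^Ct\,\Id.
\end{equation}

Let $w\in\mathcal W_0$. Remove the terms $\chi$ from $\phi-\phi'$, and call the result $u$. The removed part and its gradient are at most $D^C$. The gradient and Hessian of $u$ are at most $D^Ct$. Let $\mathcal U(w)$ be the set of distinct functions $u$ which arise.

There are at most $\exp(D^C)$ pairs $(\phi,\phi')$, and $P_\phi P_{\phi'}\leq e^{-|\phi-\phi'|}$. So for $R=D^{C_3}$ with $C_3$ large, the pairs with $|u|>R$ contribute at most $\Id$ to $V(w)$. Thus
\[
V(w)\leq\sum_{u\in\mathcal U(w)}\mathbf 1_{|u|\leq R}\,du^2+D^C\,\Id.
\]
For $C_4$ large, the function
\[
\Phi_u:=3R\Bigl(\sqrt{R^2+u^2}+D^{C_4}t\sum x_i^2\Bigr)
\]
satisfies $\Hess\Phi_u\geq\mathbf 1_{|u|\leq R}\,du^2$ and $|\nabla\Phi_u|\leq D^Ct$ on $Q$.

Now group the words of $\mathcal W_0$ by their ordered list $\mathbf b$ of long syllables. Let $\mathcal U_{\mathbf b}$ be the union of the sets $\mathcal U(w)$ over a group. In a function $u\in\mathcal U_{\mathbf b}$, the terms $k\log\lambda$ of the long syllables can be chosen in at most $C^J$ ways. The rest of $u$ is a linear form in $(z,a)$. Its coefficients have a fixed denominator and are at most $D^Ct^{\varepsilon'}$. Hence
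\[
\#\,\mathcal U_{\mathbf b}\leq C^J(D^Ct^{\varepsilon'})^{2d}.
\]
Sum \eqref{eq:list} over the number of syllables and the positions. At every point of $Q$, the group of $\mathbf b$ has measure at most $\omega_{\mathbf b}:=D^{CJ}\prod k_i^{-1}$. All windings are at most $e^{CD}$, so $\sum_{\mathbf b}\omega_{\mathbf b}\leq D^{CJ}$.

By \eqref{eq:main}, we may therefore take
\[
\Phi=D^C\Bigl(\sum_{\mathbf b}\omega_{\mathbf b}\sum_{u\in\mathcal U_{\mathbf b}}\Phi_u+t\sum x_i^2\Bigr).
\]
Its gradient is at most $D^{CJ}t^{1+2d\varepsilon'}$. Choose $\varepsilon'=\varepsilon/(4d)$.

\textbf{Proof of (4).}
Under the hypothesis, the windings in any word satisfy $\sum(1+k)\leq Ct^{1/4}\|w\|$. The functions $z_ia_i'-a_i$ and $z_i^2a_i''$ are bounded on $\R$. So by Lemma \ref{lem:entries},
\[
|v\phi-\phi|+|\Hess\phi(v,v)|\leq Ct^{1/4}\|w\|.
\]
The difference $F(w)-\sum P_\phi\phi$ is the entropy of the weights $P_\phi$, so it is at most $CL(w)$. For the same reason $|v\psi(w)-\psi(w)|\leq CL(w)$. Thus $|vf(w)-f(w)|\leq Ct^{1/4}\|w\|$.

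Integrate this inequality along rays, apply it to typical long words, and use \eqref{eq:lower}. We obtain the first estimate.

For $N$ weights proportional to $e^\phi$, the variance of $\phi$ is at most $C\log^2(2N)$. So for $\|w\|\leq D^{C_2}$, the variance $V(w)(v,v)$ of $v\phi$ is at most $D^Ct^{1/2}$. As in \eqref{eq:HE}, this gives $\Hess E(w)(v,v)\leq D^Ct^{1/2}$. The components of $v$ in the coordinates $x$ are at most $C/\kappa$. Lemma \ref{lem:tail}(2) now gives the second estimate.
\end{proof}

\section{Pressure volume of $\mathcal H(S)$}

\begin{thm}[Main theorem]\label{thm:main}
For $t\geq2$ we have $\Vol_\PP(\mathcal H(S)\setminus\mathcal H^t(S))\leq Ct^{-1/9}$. The pressure volume of $\mathcal H(S)$ is finite.
\end{thm}

\begin{proof}
Each $\mathcal H^t(S)$ is relatively compact. By summing over dyadic values of $t$, it suffices to bound the volume of $\{t\leq t(\rho)\leq2t\}$ by $Ct^{-1/9}$ for large $t$. We split this set into four parts. In each part we choose representatives in normal position and cover them by $D^C$ cubes.

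On a cube, suppose that $\Hess\ell(\mu)\leq\Hess\Phi$. Then \eqref{eq:P} and $h\leq2h_0$ give
\[
\PP\leq\Hess\Psi,\qquad\Psi=2h_0(\Phi-1/h).
\]
Recall that $h_0\leq D/t$. By Lemma \ref{lem:cube} and Proposition \ref{prop:hess}, Lemma \ref{lem:convex} always applies with $R=t^C$. When $D=(\log t)^4$, it applies with $R=C_\varepsilon t^\varepsilon$ for any $\varepsilon>0$.

\textbf{Case $\theta\leq(\log t)^4$.}
Take $D=(\log t)^4$, and representatives with properties (a) and (c) of Proposition \ref{prop:chart}.

Consider first those which have a pants curve with $|\gamma|\leq t^{3/4}$. One of their gluing coordinates is at most $t^{3/4}$ in absolute value. So in each cube they lie in a union of slabs of Lebesgue measure at most $D^Ct^{-1/4}$. By Lemma \ref{lem:convex}(1), their total volume is at most
\[
C_\varepsilon D^Ct^{d\varepsilon/2-1/8}.
\]

For the other representatives, use the field $v$ of Proposition \ref{prop:hess}(4). Some length coordinate is at least $ct^{3/4}$, and the corresponding component of $v$ is at least $1$ on $Q$. Put $G=v(1/h)-1/h$. Then $vG=\Hess(1/h)(v,v)$, and $|G|\leq D^Ct^{1/4}$ by \eqref{eq:P}. Integration by parts gives $|\int_QvG\,dx|\leq D^Ct^{1/4}$. Therefore
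\[
\int_Q\PP(v,v)\,dx\leq2h_0\int_Q\bigl(\Hess\ell(\mu)(v,v)-vG\bigr)\,dx\leq D^Ct^{-1/2}.
\]
By Lemma \ref{lem:convex}(2), the total volume is at most $C_\varepsilon D^Ct^{d\varepsilon/2-1/4}$. For small $\varepsilon$, both contributions are at most $Ct^{-1/9}$.

\textbf{Case $\theta>(\log t)^4$.}
Take $D=t^2$. Consider first the representations which have a primitive curve with $h|\gamma|<e^{-\sqrt\theta}$. Choose representatives with properties (a) and (c). Then $\gamma\in\mathcal P$, and one gluing coordinate is at most $Cte^{-(\log t)^2}$ in absolute value. By Lemma \ref{lem:convex}(1), the total volume is at most $t^Ce^{-(\log t)^2/2}$.

For the remaining representations, choose the representatives of Proposition \ref{prop:rare}. Each cube then has a pants curve $\gamma$ with $p_\gamma\leq e^{-c(\log t)^4}$ throughout the cube. Let $x_i$ be one of its gluing coordinates. Integrate \eqref{eq:P} in $x_i$, using $\partial_i(1/h)=\partial_i\ell(\mu)$ at the endpoints. Proposition \ref{prop:hess}(2) gives
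\[
\int_Q\PP(\partial_i,\partial_i)\,dx\leq t^Ce^{-c(\log t)^4}.
\]
By Lemma \ref{lem:convex}(2), the total volume is at most $t^Ce^{-c(\log t)^4}$.

Both contributions in this case decay faster than any power of $t$, which completes the proof.
\end{proof}

\section{Isometries of the pressure metric}

Let $\Mod^\pm(S)$ be the extended mapping class group and let $\mathcal C(S)$ be the curve complex. The natural map $\Mod^\pm(S)\to\operatorname{Aut}\mathcal C(S)$ is onto, and finite index subgroups of $\operatorname{Aut}\mathcal C(S)$ have trivial centralizer; see \cite{Kid10} and the references there.

\begin{thm}[Kida \cite{Kid10}]\label{thm:kida}
Let $\Gamma$ be a finite index subgroup of $\Mod^\pm(S)$, embedded as a lattice in a locally compact second countable group $I$. Then the natural map $\Gamma\to\operatorname{Aut}\mathcal C(S)$ extends to a continuous homomorphism $I\to\operatorname{Aut}\mathcal C(S)$ with compact kernel.
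\end{thm}

\begin{thm}\label{thm:isom}
The isometry group $I$ of $(\Hit,\PP)$ has a compact normal subgroup $K$ such that every isometry is the composition of an element of $K$ and an extended mapping class. In particular, the image of $\Mod(S)$ has finite index in every discrete group of isometries containing it.
\end{thm}

\begin{proof}
The group $I$ is a second countable Lie group acting properly on $\Hit$. Let $\Gamma$ be a torsion-free normal subgroup of finite index in $\Mod^\pm(S)$. It acts freely and properly on $\Hit$, so it embeds discretely in $I$.

Fix a left Haar measure on $I$ and a compact set $W\subset\Hit$ of positive volume. For any $y\in\Hit$, the set $\{u\in I:y\in uW\}$ lies in a left translate of the compact set $\{u:uW\cap W\neq\emptyset\}$. So its measure is bounded independently of $y$. Compute the measure of $\Gamma\backslash\{(u,y):y\in uW\}$ in two ways:
\[
\Vol(\Gamma\backslash I)\cdot\Vol_\PP(W)\leq C_W\Vol_\PP(\Gamma\backslash\Hit).
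\]
The right side is finite by Theorem \ref{thm:main}. So $\Gamma$ is a lattice in $I$.

Let $K$ be the kernel of the homomorphism of Theorem \ref{thm:kida}. This homomorphism agrees with the natural one on all of $\Mod^\pm(S)$, because both induce the same conjugation on the image of $\Gamma$. The natural map is onto, which proves the first claim. The second follows because a discrete subgroup of $I$ meets $K$ in a finite group.
\end{proof}

\end{document}
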